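# The α-invariant of a very general hypersurface of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a very general hypersurface $X\subset\mathbb P^{n+1}$ of sufficiently large degree $d$ has $\alpha(X,H)=n/d^{1/n}$. For surfaces, $d\ge148$ suffices. The α-invariant is therefore usually irrational and computed by no divisor, and the Seshadri constant of $H$ is maximal at every point. We also construct smooth quintic surfaces with $\alpha<\alpha_1$.

## 1. Introduction

We work over $\mathbb C$. For a smooth hypersurface $X\subset\mathbb P^{n+1}$ with hyperplane class $H$, put
$$\alpha_k(X,H)=\min_{D\in|kH|}k\cdot\operatorname{lct}(X,D)\in\mathbb Q,\qquad \alpha(X,H)=\inf_k\alpha_k(X,H).$$
Tian [Ti, Conjectures 5.3 and 5.4] predicted that $\alpha=\alpha_k$ for large $k$, and in this setting even that $\alpha=\alpha_1$.

**Previous results.** Ahmadinezhad, Cheltsov and Schicho [ACS] studied smooth surfaces of degree $d$ in $\mathbb P^3$. They showed that $\alpha=\alpha_1$ for $d=4$, as was known for $d\le3$. They proved $\alpha\le 2/\sqrt d$ and deduced that $\alpha<\alpha_1=3/4$ for general surfaces of degree $d\ge8$. The lower bound recorded there, due to Cheltsov, is $2/d$. They also gave special counterexamples of degrees 6 and 7. They left open the value of $\alpha$ for general surfaces of every degree $d\ge5$, and the existence of a quintic counterexample.

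Jin [Ji] disproved eventual stabilization on a polarized rational surface. In his example $\alpha=\alpha_k=1/8$ for all even $k$.

OpenAI recently proved Nagata's conjecture [O1] and the maximality of Seshadri constants at sufficiently many very general points [O2]. Tevelev [Te] proved the valuative Nagata conjecture of [DHKRS] for weight ratios greater than 9. Rollenske [Ro] then proved that $\varepsilon(H;p)=\sqrt d$ at a *very general point* of a very general surface of degree $d=4$, $d=6$ or $d\ge8$. These results do not determine $\alpha$, which depends on all points and all valuations.

**New results.**

**Theorem A.** *For every $n\ge2$ there is an integer $d_0(n)$ such that a very general hypersurface $X\subset\mathbb P^{n+1}$ of degree $d\ge d_0(n)$ satisfies*
$$\alpha(X,H)=\frac{n}{d^{1/n}}.$$
*One can take $d_0(2)=148$.*

**Corollary B.** *Let $X$ be as in Theorem A.*

1. *If $d$ is not an $n$-th power, then $\alpha(X,H)$ is irrational, and $\alpha(X,H)<\alpha_k(X,H)$ for every $k$.*
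2. *The Seshadri constant $\varepsilon(H;p)$ equals $d^{1/n}$ at every point $p\in X$.*
3. *The stability threshold is $\delta(X,H)=(n+1)/d^{1/n}$.*

**Theorem C.** *For every $d\ge5$ there is a smooth surface of degree $d$ in $\mathbb P^3$ with $\alpha_2\le 3/d<3/4\le\alpha_1$. Hence $\alpha=\alpha_1$ holds for all smooth surfaces of degree $d$ if and only if $d\le4$.*

We do not determine $\alpha$ for very general surfaces of degree $5\le d\le147$. For $n\ge3$ our $d_0(n)$ is not explicit.

**Method.** We show that Nagata-type inequalities fail only in *large codimension*, first for jets of hypersurface germs (§3) and then for pointed hypersurfaces (§4). The valuations that matter for $\alpha$ depend on boundedly many parameters, so a dimension count excludes all bad ones (§§5–6).

## 2. Two lemmas

The codimension of a closed set is the least codimension of a component, and is $\infty$ for the empty set. The symbol $\operatorname{codim}_o$ takes into account only components through $o$. We often use the following standard fact.

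> (★) Under a morphism of smooth varieties, every component of the preimage of an irreducible closed set of codimension $c$ has codimension at most $c$.

Let $R=\mathbb C[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$. For $a\in\mathbb R_{>0}^n$, the *$a$-weight* of $x^\nu$ is $\sum\nu_i/a_i$. Let $P(a)$ be the span of the monomials of weight $\le1$, and let $I(a)$ be the ideal generated by those of weight $>1$. With $\mathbf 1=(1,\dots,1)$, the space $P(k\mathbf 1)$ consists of the polynomials of degree $\le k$.

For a smooth curve germ $\gamma$ on a smooth surface and $t\ge1$, choose local coordinates with $\gamma=\{y=0\}$ and put
$$v_{\gamma,t}\Big(\sum c_{ij}x^iy^j\Big)=\min\{i+tj:c_{ij}\ne0\}.$$
For any integer $e\ge t$, this valuation depends only on the length $e$ jet of $\gamma$, that is, on the ideal $(y,x^e)$. For $b_1\ge b_2$, put $I_\gamma(b)=\{g:v_{\gamma,b_1/b_2}(g)>b_1\}$. This is $I(b)$ in the coordinates $(x,y)$.

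**Lemma 2.1.** *Let the diagonal torus of $GL_n$ act on a smooth variety $J$ with a fixed point $o$. Let $(\mathfrak i_\xi)_{\xi\in J}$ be an equivariant algebraic family of ideals of $R$ of constant finite colength. For a finite-dimensional space $W$ of polynomials, put*
$$\mathcal N(W)=\{\xi\in J:W\cap\mathfrak i_\xi\ne0\}.$$
*If $W\cap I(a)=0$, then $\operatorname{codim}_o\mathcal N(W)\ge\operatorname{codim}_o\mathcal N(P(a))$.*

*Proof.* Choose positive integer weights $w$, nearly proportional to $(1/a_i)$, for which every monomial of $P(a)$ has smaller weight than every monomial of $I(a)$. Put $W_\lambda=\{g(\lambda^wx):g\in W\}$. The limit $W_0$ in the Grassmannian is spanned by the lowest weight parts of elements of $W$. Hence $W_0\subset P(a)$.

The set $\{(\lambda,\xi):\xi\in\mathcal N(W_\lambda)\}$ is closed in $\mathbb A^1\times J$. Its fibres over $\lambda\ne0$ are torus translates of $\mathcal N(W)$. Now apply upper semicontinuity of local fibre dimension along $\mathbb A^1\times\{o\}$. ∎

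The next lemma is a weighted form of the valuative Nagata theorem. Its proof adapts the idea of [O1, Te]: pass to the normal cone of a cubic, and let the cubic acquire a node.

**Lemma 2.2.** *Let $a,u\in\mathbb R^2_{>0}$ satisfy $u_1u_2=a_1a_2$ and $u_1\ge3\max(a_1,a_2)$. Then $P(a)\cap I_\gamma(u)=0$ for a general smooth germ $\gamma$ at the origin.*

*Proof.* The condition is open in the jet of $\gamma$, and $P(a)$ is translation invariant. It is therefore enough to find one germ at one point of $\mathbb C^2$. By symmetry assume $a_1\ge a_2$. Put
$$\ell=3a_1,\qquad h=a_2/3,\qquad \ell_i=\ell(1-i/h).$$
Since $h<\ell$, we can write $u_1=mh+\theta\ell$ with $m\in\mathbb Z$ and $0<\theta<1$. Let $\Delta_\theta$ be the closed triangle with vertices $(-\theta\ell,0)$, $((1-\theta)\ell,0)$, $(0,h)$. Choose a rational number $p/N\in(0,1)$ so close to $\theta$ that all lattice points of $\Delta_{p/N}$ lie in $\Delta_\theta$.

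*Step 1.* Let $\gamma$ be the germ $Y=U^m$ at $(U,Y)=(1,1)$. We claim that no nonzero Laurent polynomial $g(U,Y)$ supported in $\Delta_\theta$ lies in $I_\gamma(u)$.

In the variables $U$ and $T=Y/U^m$, the apex of the triangle becomes $(mh,h)$. Since $u_1\ge\ell$, we have $mh\ge(1-\theta)\ell$. The new triangle thus has horizontal width $u_1$ and area $u_1u_2/2$. Its vertical chords of length at least $\beta$ lie over an interval of length $u_1(1-\beta/u_2)$.

Write $g=(T-1)^\beta g_1$ with $g_1(U,1)\ne0$. Every nonempty column of the support of $g$ has length at least $\beta$. So the exponents of $g_1(U,1)$ lie in that interval, and its order at $U=1$ is at most $u_1(1-\beta/u_2)$. This proves the claim.

*Step 2.* Let $q=x_1^3+x_2^3+x_1x_2$, an irreducible nodal cubic. Choose analytic coordinates at its node with $q=\xi\eta$. For integers $0\le i\le h$, let $Q_i$ be the span of the monomials of $a$-weight $\le1-i/h$ and $x_2$-degree $\le2$. Division with remainder gives
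$$P(a)=\bigoplus_i(q-c)^iQ_i\qquad\text{for every }c\in\mathbb C.\tag{1}$$

Take $g_t\in Q_i[[t]]$ with $g_0\ne0$. Let $\sigma$ and $\sigma'$ be the orders of $g_0$ on the branches $\eta=0$ and $\xi=0$. Since $q\nmid g_0$ and $\deg g_0\le\ell_i/3$, Bézout's theorem gives $\sigma+\sigma'\le\ell_i$.

Write $g_t(\xi,t^N/\xi)=\sum_{s\in\mathbb Z}c_s(t)\xi^s$. Then
$$\operatorname{ord}c_s\ge\max(0,-Ns),\qquad \operatorname{ord}c_\sigma=0,\qquad \operatorname{ord}c_{-\sigma'}=N\sigma'.$$
Substitute $\xi=t^pU$. The resulting *restriction* of $g_t$ has $t$-order at most
$$\min\{p\sigma,(N-p)\sigma'\}\le p(N-p)\ell_i/N.\tag{2}$$
The coefficient of $U^s$ has $t$-order at least $\max\{ps,-(N-p)s\}$. Hence, if $U^s$ occurs in the lowest term in $t$, then $(s,i)\in\Delta_{p/N}$.

By (2), the elements of $Q_i((t))$ whose restriction has no pole at $t=0$ form a $\mathbb C[[t]]$-lattice. Choose a basis of it in $Q_i[t,t^{-1}]$. At $t=0$, the restrictions of this basis are linearly independent, since a relation would allow division by $t$ within the lattice. They involve only powers $U^s$ with $(s,i)\in\Delta_\theta$.

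*Step 3.* For $0<|\epsilon|\ll|t|^N\ll1$, define local coordinates $(U,Y)$ near $(1,1)$ by $\xi=t^pU$ and $q=t^N+\epsilon Y$. By (1), $P(a)=\bigoplus Y^iQ_i$. Use the bases of Step 2, and let first $\epsilon\to0$ and then $t\to0$. The resulting basis of $P(a)$ converges near $(1,1)$ to linearly independent Laurent polynomials supported in $\Delta_\theta$.

By Step 1 these are independent modulo $I_\gamma(u)$. The same therefore holds for the basis of $P(a)$ for suitable nonzero $t$ and $\epsilon$. ∎

## 3. Nagata-type inequalities fail only in large codimension

In this section the variables are $x'=(x_1,\dots,x_{n-1})$ and $z$. Let $J$ be the vector space of polynomials $\phi(x')$ with $\phi(0)=0$ and degree below a sufficiently large bound. For $a,b\in\mathbb R^n_{>0}$, define
$$\mathcal N(a,b)=\{\phi\in J:\ g(x',z+\phi(x'))\in I(b)\text{ for some }0\ne g\in P(a)\}.$$
This set is closed, and its codimension does not depend on the large degree bound. Rescaling $z$ shows that it is a cone, so every component contains $0$. Put
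$$\kappa(a,b)=\inf_{s>0}\operatorname{codim}\mathcal N(sa,sb).$$

**Proposition 3.1.** *Let $n=2$ and $a_1a_2=b_1b_2$. Put $\mu=\max(a_1,a_2)$ and $j=\lceil3\mu/b_2\rceil$. If $r\ge1$ is an integer with $rjb_2\le b_1$, then $\kappa(a,b)\ge r$.*

*Proof.* The hypotheses are scale invariant, so it suffices to bound $\operatorname{codim}\mathcal N(a,b)$. They imply $b_1\ge b_2$, $b_1\ge3r\mu$ and $j\ge3b_1/\mu>r$.

Put $u=(jb_2,\ b_1/j)$. Lemma 2.2 gives a polynomial $\psi$ with $\psi(0)=0$ such that, in the coordinates
$$X=z,\qquad Y=x_1-\psi(z),$$
the original space $P(a)$ meets $I(u)$ trivially.

Apply Lemma 2.1 in these coordinates to the ideals $I_\gamma(b)$. The parameter space is the variety of jets of all smooth germs at the origin, which contains $J$ as an open chart. The fixed point is $o=\{X=0\}$, corresponding to $\phi=0$. It remains to show that $\operatorname{codim}_o\mathcal N(P(u))\ge r$.

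For $c\in\mathbb C^r$, let $\gamma_c$ be the germ defined by
$$f_c=X^j+X-(c_1Y+\dots+c_rY^r).$$
Then $\gamma_0=o$. By (★), it suffices to prove that $P(u)\cap I_{\gamma_c}(b)=0$ for every $c\ne0$.

First, $f_c$ is irreducible. The polynomial $X^j+X$ has simple critical points with distinct critical values. So the Galois group of $X^j+X-T$ over $\mathbb C(T)$ is transitive and generated by transpositions, and equals $S_j$. The substitution $T=\sum c_iY^i$ is a field extension of degree at most $r<j$. It replaces $S_j$ by a subgroup of index less than $j$, and every such subgroup is transitive.

We finish with a Bézout argument, as in [DHKRS, Proposition 2.22]. The $u$-weighted degree of $f_c$ is $1/b_2$, because $rj/b_1\le1/b_2$. Write $0\ne g\in P(u)$ as $f_c^\beta g_1$ with $f_c\nmid g_1$. Then $g_1$ has weighted degree at most $1-\beta/b_2$.

As $Y\to\infty$, the roots of $f_c$ satisfy $X=O(|Y|^{r/j})$, and $r/j\le u_2/u_1$. Hence the nonzero resultant $\operatorname{Res}_X(f_c,g_1)$ has degree at most
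$$ju_2(1-\beta/b_2)=b_1(1-\beta/b_2).$$
This bounds the order of $g_1$ on $\gamma_c$. Therefore $v_{\gamma_c,b_1/b_2}(g)\le b_1$, as required. ∎

To pass to higher dimension we change two coordinates at a time, as is done for symplectic embeddings of ellipsoids in [BH].

**Lemma 3.2.**

1. *For all $a,a',b$ we have $\kappa(a,b)\ge\min\{\kappa(a,a'),\kappa(a',b)\}$.*
2. *If $a$ and $b$ differ only in positions $i$ and $n$, then $\kappa(a,b)\ge\kappa((a_i,a_n),(b_i,b_n))$.*

*Proof.* By scaling, it suffices in both cases to bound $\operatorname{codim}\mathcal N(a,b)$.

(1) Let $Z$ be a component of $\mathcal N(a,b)$ of codimension less than $\kappa(a,a')$. Choose $\phi_0\in Z\setminus\mathcal N(a,a')$. The space $W=\{g(x',z+\phi_0):g\in P(a)\}$ meets $I(a')$ trivially. For the ideals $\mathfrak i_\phi=\{g:g(x',z+\phi)\in I(b)\}$, we have $0\in Z-\phi_0\subset\mathcal N(W)$. Lemma 2.1 gives $\operatorname{codim}Z\ge\kappa(a',b)$.

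(2) By (★), we may intersect the cone $\mathcal N(a,b)$ with the subspace of polynomials $\phi(x_i)$. Let $g$ witness that such a $\phi$ belongs to $\mathcal N(a,b)$. Expand $g$ in the variables other than $x_i,z$, and take a nonzero coefficient $g_1(x_i,z)$. Let $1-s$ be the weight of the corresponding monomial.

If $s=0$, then $g_1$ is a nonzero constant that vanishes at the origin, which is absurd. So $s>0$, and $g_1$ witnesses $\phi\in\mathcal N(s(a_i,a_n),s(b_i,b_n))$. Only finitely many values of $s$ occur. ∎

**Corollary 3.3.** *Let $r\ge1$ be an integer.*

1. *If $\prod b_i=1$ and $b_1,\dots,b_{n-1}\ge4r$, then $\kappa(\mathbf 1,b)\ge r$.*
2. *If $n=2$ and $\tau\ge9r^2+r$, then $\kappa(\mathbf 1,(\sqrt\tau,1/\sqrt\tau))\ge r$.*

*Proof.* (1) Join $\mathbf 1$ to $b$ through the vectors
$$(b_1,\dots,b_i,1,\dots,1,(b_1\cdots b_i)^{-1}).$$
Each step changes two entries. Proposition 3.1 applies to these entries with $\mu=1$, since $r\lceil3/y\rceil y\le4r$ for $0<y\le1$. Now use Lemma 3.2.

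(2) We need $rj\le\tau$ for $j=\lceil3\sqrt\tau\rceil\ge9r+1$. If $j=9r+1$, this is the hypothesis. Otherwise $\tau>(j-1)^2/9>j(j-2)/9\ge rj$. ∎

## 4. Pointed hypersurfaces

Let $\mathcal F$ be the affine space of polynomials
$$F(x_1,\dots,x_n,z)=z+(\text{terms of degrees }2,\dots,d).$$
Every degree $d$ hypersurface with a marked smooth point has such an equation. The functions $x_1,\dots,x_n$ identify its completed local ring at the origin with $R$.

Let $V_k$ be the space of polynomials of degree $\le k$ in $(x,z)$. Then $V_k/FV_{k-d}$ is the space of sections of $\mathcal O(k)$ on the hypersurface. For an $\mathfrak m$-primary ideal $\mathfrak a\subset R$, put
$$\mathcal B_k(\mathfrak a)=\{F\in\mathcal F:\ V_k/FV_{k-d}\to R/\mathfrak a\text{ is not injective}\}.$$
This is the degeneracy locus of a map of vector bundles. The condition is therefore closed, also when $\mathfrak a$ varies in a flat family.

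**Proposition 4.1.** *Fix positive integers $r,\Lambda$. Define $m_0=1$, $l_i=(\Lambda+1)m_{i-1}$ and $m_i=l_i+r-1$. Assume*
$$d\ge(\Lambda+1)(m_1+\dots+m_{n-1}).$$
*Let $b_1\ge\dots\ge b_n\ge1$ with $b_1\le\Lambda b_n$, and put $\bar b=(b_1,\dots,b_{n-1},b_n/d)$. Then for all $k\ge1$,*
$$\operatorname{codim}\mathcal B_k(I(kb))\ge\min\{r,\kappa(\mathbf 1,\bar b)\}.$$

*Proof.* Let $Z$ be a component of codimension $c<r$. We show that $c\ge\kappa(\mathbf 1,\bar b)$.

*Step 1: $Z$ contains $z-x_n^d$.* Consider the connected group generated by rescalings of the variables and the shears $x_i\mapsto x_i+\mu_ix_n$ for $i<n$. It acts on $\mathcal F$, after renormalizing the coefficient of $z$. It preserves $I(kb)$ because $x_n$ has the largest weight. Hence it preserves $Z$. Scaling all variables to zero gives $z\in Z$.

The forms $f(x_1,\dots,x_n)$ of degree $d$ make up a space of dimension greater than $c$. By (★), $z+f\in Z$ for some $f\ne0$. After a shear, $x_n^d$ occurs in $f$. Now scale $x'=(x_1,\dots,x_{n-1})$ to zero and rescale $x_n$.

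*Step 2: a better point of $Z$.* Apply (★) successively to the $r$-dimensional spaces $\langle x_i^{l_i},\dots,x_i^{m_i}\rangle$ for $i<n$. We obtain nonzero elements $\phi_i$ of these spaces such that
$$\Psi_0-x_n^d\in Z,\qquad \Psi_0=z-\phi_1(x_1)-\dots-\phi_{n-1}(x_{n-1}).$$
Let $\mathcal F'\subset\mathcal F$ consist of the polynomials $\Psi(x',z)$ not involving $x_n$. Put $Z'=\{\Psi\in\mathcal F':\Psi-x_n^d\in Z\}$. By (★), $Z'$ has codimension at most $c$ in $\mathcal F'$ at $\Psi_0$.

*Step 3: passing to jets.* Solve $\Psi=0$ as $z=\phi_\Psi(x')$. This defines a morphism
$$\pi:\mathcal F'\to(x')^2/(x')^{\Lambda d},\qquad\Psi\mapsto\phi_\Psi.$$
We claim that $\pi$ is smooth at $\Psi_0$. Up to sign, its differential is restriction to $\{\Psi_0=0\}$.

The polynomial $z-\phi_1-\dots-\phi_{i-1}$ has degree at most $m_{i-1}$. The lowest degree form of its restriction is a nonzero multiple of $x_i^{e_i}$, where $l_i\le e_i\le m_i$. Take products of these polynomials and the variables $x_i$. Every monomial $x'^\nu$ with $|\nu|<\Lambda d$ is then the lowest form of the restriction of a polynomial of degree at most
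$$\sum_{i<n}\Big(\frac{\nu_i\,m_{i-1}}{l_i}+m_i\Big)\le\frac{\Lambda d}{\Lambda+1}+\frac d{\Lambda+1}=d.$$
So polynomials of degree $\le d$ surject onto $\mathbb C[x']/(x')^{\Lambda d}$. A preimage of an element of $(x')^2$ has no constant term and no terms linear in $x'$. Its term linear in $z$ can be removed by subtracting a multiple of $\Psi_0$. This proves the claim.

*Step 4: cyclic covers.* We use the eigenspace decomposition, as in [Ro]. Let $\Psi\in Z'$. On the hypersurface $x_n^d=\Psi$ there is a nonzero section
$$G=\sum_{i<d}x_n^iG_i(x',z),\qquad\deg G_i\le k-i,$$
whose germ lies in $I(kb)$. Expand $G_i$ in the local coordinates $(x',\Psi)$. A monomial $x'^\nu\Psi^e$ contributes $x'^\nu x_n^{de+i}$ to $G$, and there is no cancellation. Its $\bar b$-weight therefore exceeds $k-i/b_n\ge k-i$.

Choose $i$ with $G_i\ne0$. Then $G_i$ is not constant, so $i<k$. Since $\Psi$ is a unit times $z-\phi_\Psi$, we conclude that the jet of $\phi_\Psi$ lies in
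$$\bigcup_{s=1}^k\mathcal N(s\mathbf 1,s\bar b).$$

This union is invariant under adding linear forms to $\phi$, because linear substitutions preserve $P(s\mathbf 1)$. It is also invariant under adding elements of $(x')^{\Lambda d}$, because their weights are at least $\Lambda d/b_1\ge d/b_n$, the weight of $z$. It thus defines a closed subset of codimension at least $\kappa(\mathbf 1,\bar b)$ in the target of $\pi$, and this subset contains $\pi(Z')$. Steps 2 and 3 give $c\ge\kappa(\mathbf 1,\bar b)$. ∎

**Corollary 4.2.** *Given $n,r,\Lambda$, the following holds for all sufficiently large $d$. If $\prod b_i=d$ and $\max b_i\le\Lambda\min b_i$, then $\operatorname{codim}\mathcal B_k(I(kb))\ge r$ for every $k$.*

*Proof.* For large $d$ we have $b_i\ge d^{1/n}/\Lambda\ge4r$. Reorder the variables, and apply Proposition 4.1 and Corollary 3.3(1). ∎

**Lemma 4.3.** *Let $w$ be a vector of positive integers. Let $\mathfrak a_0$ be the flat limit of $\mathfrak a_\lambda=\{g(\lambda^wx):g\in\mathfrak a\}$ as $\lambda\to0$. Then $\operatorname{codim}\mathcal B_k(\mathfrak a)\ge\operatorname{codim}\mathcal B_k(\mathfrak a_0)$.*

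*Proof.* The map $F\mapsto\lambda^{-1}F(\lambda^wx,\lambda z)$ identifies $\mathcal B_k(\mathfrak a)$ with $\mathcal B_k(\mathfrak a_\lambda)$. As $\lambda\to0$, the image of every $F$ tends to $z$. Apply upper semicontinuity of local fibre dimension to the closed set $\{(\lambda,F):F\in\mathcal B_k(\mathfrak a_\lambda)\}$ at $(0,z)$. ∎

## 5. Theorem A for surfaces

The upper bound in Theorem A is the count used in [ACS], and works in every dimension. Since $h^0(X,kH)\sim dk^n/n!$, for each $u<d^{1/n}$ and large $k$ some $D\in|kH|$ has multiplicity at least $ku$ at a given point. Then $\operatorname{lct}(D)\le n/(ku)$. It remains to prove the lower bound.

**Proposition 5.1.** *Let $S\subset\mathbb P^3$ be very general of degree $d\ge148$. For every point $p\in S$, every smooth germ $\gamma\subset S$ at $p$, every $D\in|kH|$ and every $t\in[1,4]$,*
$$v_{\gamma,t}(D)\le k\sqrt{dt}.$$

*Proof.* By continuity in $t$ and countability, we may fix $k$ and a rational $t$. Put $e=\max(2,\lceil t\rceil)$, $r=e+2$ and $b=(\sqrt{dt},\sqrt{d/t})$.

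For $e=2,3,4$, the numbers $9r^2+r$ are $148,230,330$, while $dt$ is at least $148,296,444$. So Corollary 3.3(2) applies with $\tau=dt$. Proposition 4.1 applies with $\Lambda=4$, since $d\ge50$. Together they give
$$\operatorname{codim}\mathcal B_k(I(kb))\ge e+2.$$

Consider the triples consisting of a smooth surface $S$, a point $p\in S$, and the length $e$ jet of a germ $\gamma\subset S$ at $p$, for which the inequality fails for some $D$. Such a triple determines the flag $p\in T_p\gamma\subset T_pS$, and flags form a variety of dimension 6.

For a fixed flag, choose coordinates in which $S$ has equation $F\in\mathcal F$ and $\gamma=\{x_2=\eta(x_1)\}$, with $\eta\in(x_1^2)/(x_1^e)$. Failure means $F\in\mathcal B_k(I_\gamma(kb))$. For $w=(1,1)$, the limit of $I_\gamma(kb)$ is $I(kb)$. By Lemma 4.3, failure has codimension at least $e+2$ in $\mathcal F$ for each $\eta$. The bad triples therefore have dimension at most
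$$6+(e-2)+\dim\mathcal F-(e+2)=\dim\mathcal F+2.$$
Since $\dim|\mathcal O_{\mathbb P^3}(d)|=\dim\mathcal F+3$, they do not dominate the space of surfaces. ∎

On a smooth surface, log canonical thresholds are determined by monomial valuations in suitable local coordinates (Varchenko; see [KSC, Theorem 6.40] and [FJ]):
$$\operatorname{lct}_p(D)=\inf_{\gamma,\ t\ge1}\frac{1+t}{v_{\gamma,t}(D)}.$$
For $t\le4$, Proposition 5.1 gives $v_{\gamma,t}(D)\le k\sqrt{dt}\le(1+t)k\sqrt d/2$. For $t\ge4$, it gives $v_{\gamma,t}(D)\le\frac t4v_{\gamma,4}(D)\le tk\sqrt d/2$. Hence $k\operatorname{lct}_p(D)\ge2/\sqrt d$ for all $p$ and $D$. This proves Theorem A for $n=2$ and $d\ge148$. ∎

## 6. Theorem A in every dimension

Let $X$ be defined by a form whose coefficients are algebraically independent over $\mathbb Q$. Take any $p\in X$, and choose coordinates in which $(X,p)$ has equation $F\in\mathcal F$. The original form is recovered from $F$ by a matrix in $GL_{n+2}$. So the coefficients of $F$ generate a field of transcendence degree at least $\dim\mathcal F-(n+2)^2$.

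The étale coordinates $x_1,\dots,x_n$ identify $\mathfrak m$-primary ideals and divisorial valuations centred at $p$ with those at $0\in\mathbb C^n$. Fields of definition refer to these coordinates. Write $A(v)$ for log discrepancy and $\mathcal J$ for multiplier ideals.

**Lemma 6.1.** *Given $n$ and $h$, the following holds for all sufficiently large $d$. Let $\mathfrak a$ be an $\mathfrak m$-primary ideal defined over a field of transcendence degree at most $h$ over $\mathbb Q$. Suppose that $\mathfrak a$ contains a local equation of some $D\in|kH|$, and put $M=kd^{1/n}/n$. Then every divisorial valuation $v$ centred at $p$ satisfies*
$$v(\mathfrak a)\le MA(v),\qquad v(\mathfrak a)\le2^{-1/n}M\big(A(v)+v(\mathfrak m)\big).\tag{3}$$

*Proof.* The set $\mathcal B_k(\mathfrak a)$ is defined over the same field as $\mathfrak a$ and contains $F$. So its codimension is at most $h+(n+2)^2$. Choose the weights in Lemma 4.3 so that $\mathfrak a_0$ is monomial. Then $\mathcal B_k(\mathfrak a_0)$ satisfies the same bound.

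Apply Corollary 4.2 with $r=h+(n+2)^2+1$ and $\Lambda=2n^n$. It shows that $\mathfrak a_0\not\subset I(kb)$ whenever $\prod b_i=d$ and $\max b_i\le\Lambda\min b_i$. Equivalently, the monomial valuation $v_w$ with positive weights $w$ satisfies
$$v_w(\mathfrak a_0)\le nM(w_1\cdots w_n)^{1/n}\qquad\text{if }\max w_i\le\Lambda\min w_i.$$
Recall that $A(v_w)=\sum w_i$ and $v_w(\mathfrak m)=\min w_i$. For these $w$, the arithmetic–geometric mean inequality gives both bounds (3) for $\mathfrak a_0$. For the second, apply it with the smallest weight doubled.

For any other $w$, raise all weights smaller than $\max w_i/\Lambda$ to that value. This gives
$$v_w(\mathfrak a_0)\le nM\Lambda^{-1/n}\max w_i=2^{-1/n}M\max w_i,$$
so both bounds hold again. Computing on a toric log resolution, we find that $\mathcal J(\mathfrak a_0^c)$ has colength $0$ for $c<1/M$, and colength at most $1$ for $c<2^{1/n}/M$.

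The same is true of $\mathcal J(\mathfrak a^c)$. Indeed, let $\mathfrak A$ be the ideal of the family $(\mathfrak a_\lambda)$ on $\mathbb C^n\times\mathbb A^1$. Then $\mathcal O/\mathcal J(\mathfrak A^c)$ is a finite $\mathbb C[\lambda]$-module. By generic restriction, its general fibre has the length of $R/\mathcal J(\mathfrak a^c)$. By the restriction theorem, its special fibre is a quotient of $R/\mathcal J(\mathfrak a_0^c)$. See [La, Theorems 9.5.35 and 9.5.1].

Thus $1\in\mathcal J(\mathfrak a^c)$ for $c<1/M$, and $\mathfrak m\subset\mathcal J(\mathfrak a^c)$ for $c<2^{1/n}/M$. Every $f\in\mathcal J(\mathfrak a^c)$ satisfies $v(f)+A(v)>c\,v(\mathfrak a)$, so (3) follows. ∎

The next lemma follows Xu's use of bounded complements in [Xu].

**Lemma 6.2.** *Given $n$ and $C$, there is $h$ with the following property. Let $\mathfrak m^N\subset\mathfrak g\subset\mathfrak m$ be an ideal with $N\operatorname{lct}(\mathfrak g)\le C$. Then $\operatorname{lct}(\mathfrak g)$ is computed by a divisorial valuation defined over a field of transcendence degree at most $h$.*

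*Proof.* By a result of Li and Xu [Xu, Lemma 2.7], the threshold of an $\mathfrak m$-primary ideal is computed by a Kollár component. Its valuation $v$ satisfies $A(v)=\operatorname{lct}(\mathfrak g)v(\mathfrak g)\le Cv(\mathfrak m)$.

By Birkar's theorem ([Bi, Theorem 1.8], in the form [Xu, Theorem 2.14]), every Kollár component is a log canonical place of an $N_0$-complement, where $N_0$ depends only on $n$. That is, there is a function germ $f$ with $\operatorname{lct}(f)=1/N_0$ and $v(f)=N_0A(v)$.

Put $\mathfrak c=(f)+\mathfrak m^{\lceil N_0C\rceil}$. Then $v(\mathfrak c)=N_0A(v)$ and $\operatorname{lct}(\mathfrak c)\ge1/N_0$, so $v$ computes $\operatorname{lct}(\mathfrak c)$. The ideal $\mathfrak c$ involves boundedly many Taylor coefficients of $f$. It is therefore defined over an algebraically closed field $K$ of bounded transcendence degree.

Take a log resolution of $\mathfrak c$ over $K$. A divisorial valuation computing the threshold is monomial along a stratum of this resolution [Xu, Lemma 2.4]. Hence $v$ is defined over $K$. ∎

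*Proof of Theorem A.* Put $L=(n+1)/(2^{1/n}-1)$. Take $h$ from Lemma 6.2 for $C=L+n+1$, and let $d\ge n^n$ be large enough for Lemma 6.1. These choices depend only on $n$.

Suppose that $D\in|kH|$ has a local equation $g$ at $p$ with $\operatorname{lct}_p(g)<1/M$, where $M=kd^{1/n}/n\ge1$. Put
$$N=\lceil LM\rceil,\qquad\mathfrak g=(g)+\mathfrak m^N,\qquad\theta=\operatorname{lct}(\mathfrak g).$$
Takagi's summation formula on a smooth variety [Ta, Theorem 3.2] states that
$$\mathcal J((\mathfrak a+\mathfrak b)^c)=\sum_{\lambda+\mu=c}\mathcal J(\mathfrak a^\lambda\mathfrak b^\mu).$$
Apply it to $\mathfrak g$. For each $c<\theta$, one summand is trivial at $p$. Letting $c\to\theta$ along a subsequence, we obtain $\lambda,\mu\ge0$ with $\lambda+\mu=\theta$ such that $(g)^\lambda\mathfrak m^{N\mu}$ is log canonical at $p$. In particular $\lambda<1/M$ and $\mu\le n/N$, so $N\theta\le C$.

Let $v$ compute $\theta$ as in Lemma 6.2. Lemma 6.1 applies to $\mathfrak a=\{f:v(f)\ge v(\mathfrak g)\}$, which contains $g$ and has $v(\mathfrak a)=v(\mathfrak g)$. The first inequality in (3) gives $\theta\ge1/M>\lambda$, so $\mu>0$. We also have
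$$\lambda v(g)+\mu Nv(\mathfrak m)\le A(v)=(\lambda+\mu)\min\{v(g),Nv(\mathfrak m)\}.$$
This forces $Nv(\mathfrak m)=v(\mathfrak g)$. The second inequality in (3) now gives
$$2^{1/n}\le M\Big(\theta+\frac1N\Big)<1+\frac{(n+1)M}{N}\le1+\frac{n+1}{L}=2^{1/n},$$
a contradiction. ∎

*Proof of Corollary B.* Part (1) is immediate. Put $\rho=d^{1/n}$. By Theorem A, every $D\in|kH|$ has multiplicity at most $k\rho$ at every point $p$. For $0\le u\le\rho$, the sections vanishing to order at least $ku$ therefore inject into $\mathfrak m^{\lceil ku\rceil}/\mathfrak m^{\lfloor k\rho\rfloor+1}$. Together with the count of conditions, this gives
$$\operatorname{vol}(H-uE)=d-u^n\qquad(0\le u\le\rho)$$
on the blow-up of $p$, with exceptional divisor $E$. By [Fu, Theorem 2.3], $[0,\varepsilon(H;p)]$ is the largest interval starting at $0$ on which this formula holds. This proves (2).

By [BJ, Theorems A and C],
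$$\frac{n+1}{n}\,\alpha\le\delta\le\frac{A(E)}{d^{-1}\int_0^\rho\operatorname{vol}(H-uE)\,du}=\frac{n+1}{\rho}.$$
This proves (3). ∎

## 7. Proof of Theorem C

We use the example of [ACS, §6], with a general form in place of its Fermat factor. Put
$$Q=xw+yz,\qquad G=(y-z)^d-x^d,\qquad S=\{QU+G=0\},$$
where $U$ is general of degree $d-2\ge3$. We show that $S$ is smooth and that its plane sections have only singularities of types $A_1,A_2,A_3$. Their thresholds are $1,5/6,3/4$, so this gives $\alpha_1\ge3/4$.

*Points with $Q\ne0$.* Here $S$ is smooth by Bertini's theorem. Fix a flag consisting of such a point, a line and a plane. Take affine coordinates $(u,v)$ on the plane, centred at the point, in which the line is $v=0$. Write $U+G/Q=\sum c_{ij}u^iv^j$.

A singularity other than $A_1,A_2,A_3$ implies, for some choice of the line,
$$c_{00}=c_{10}=c_{01}=c_{20}=c_{11}=c_{30}=0,\qquad c_{02}(c_{21}^2-4c_{02}c_{40})=0.$$
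By varying $U$, we can change the coefficients with $i+j\le3$ arbitrarily while fixing $c_{40}$. These conditions thus have codimension 7. Flags depend on 6 parameters, so a general $U$ avoids them.

*The point $P=[0:0:0:1]$.* Since $U(P)\ne0$, the surface is smooth at $P$, with tangent plane $x=0$. The tangent section $yzU+(y-z)^d=0$ has a node at $P$.

*Other points $q$ with $Q=G=0$.* The $d$ planes $y-z=\zeta x$, with $\zeta^d=1$, cut the quadric in smooth conics that meet only at $P$. So $q$ lies on exactly one of these planes, say $\ell=0$, and $dQ,d\ell$ are independent at $q$. The differential of $QU+G$ at $q$ is $U\,dQ+c\,d\ell$ with $c\ne0$. Hence $S$ is smooth at $q$. Its tangent plane $\Pi$ contains the tangent line of the conic and is not tangent to the quadric at $q$.

If $\Pi=\{\ell=0\}$, the section is the union of a smooth conic and a general curve, so it is nodal. The remaining possible pairs $(q,\Pi)$ form a two-dimensional family independent of $U$.

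Fix such a pair, and take local coordinates $(u,v)$ on $\Pi$ with $v=Q$. The section is $vU+G=\sum c_{ij}u^iv^j$. Since $\ell=0$ is simply tangent to $Q=0$ in $\Pi$, we have $c_{00}=c_{10}=0$, and $c_{20}$ is a fixed nonzero number. The coefficients with $j\ge1$ and $i+j\le3$ vary arbitrarily with $U$.

A singularity requires $c_{01}=0$. If it is not a node, then $c_{02}=c_{11}^2/(4c_{20})$. If it is not a cusp either, then the cubic part vanishes on the tangent direction, which determines $c_{03}$. These are three independent conditions, so a general $U$ avoids them for all $(q,\Pi)$.

Finally, let $\gamma\subset S$ be the germ $y=z$ at $P$. Both $x$ and $y-z$ have $v_{\gamma,2}$-value at least 2. On $S$ we have $Q=-G/U$, so $v_{\gamma,2}(Q)\ge2d$. The divisor $\{Q=0\}\in|2H|$ therefore has threshold at most $3/(2d)$, and $\alpha_2\le3/d$. The assertion for $d\le4$ is in [ACS]. ∎

## References

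- [ACS] H. Ahmadinezhad, I. Cheltsov, J. Schicho, *On a conjecture of Tian*, Math. Z. 288 (2018), 217–241.
- [Bi] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).
- [BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).
- [BH] O. Buse, R. Hind, *Ellipsoid embeddings and symplectic packing stability*, Compos. Math. 149 (2013).
- [DHKRS] M. Dumnicki, B. Harbourne, A. Küronya, J. Roé, T. Szemberg, *Very general monomial valuations of $\mathbb P^2$ and a Nagata type conjecture*, Comm. Anal. Geom. 25 (2017).
- [FJ] C. Favre, M. Jonsson, *Valuations and multiplier ideals*, J. Amer. Math. Soc. 18 (2005).
- [Fu] K. Fujita, *Optimal bounds for the volumes of Kähler–Einstein Fano manifolds*, Amer. J. Math. 140 (2018).
- [Ji] C. Jin, *A counterexample to Tian's Stabilization Conjecture*, arXiv:2412.02683.
- [KSC] J. Kollár, K. Smith, A. Corti, *Rational and nearly rational varieties*, Cambridge Univ. Press, 2004.
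- [La] R. Lazarsfeld, *Positivity in algebraic geometry II*, Springer, 2004.
- [O1] OpenAI, *Nagata's conjecture for plane curves*, preprint, 2026.
- [O2] OpenAI, *Maximal Seshadri constants on arbitrary polarized surfaces* and *Maximal multipoint Seshadri constants in higher dimensions*, preprints, 2026.
- [Ro] S. Rollenske, *Transforming local positivity: from minimal valuations to irrational Seshadri constants*, arXiv:2611.18289.
- [Ta] S. Takagi, *Formulas for multiplier ideals on singular varieties*, Amer. J. Math. 128 (2006).
- [Te] J. Tevelev, *On OpenAI's proof of the Nagata conjecture*, arXiv:2610.30050.
- [Ti] G. Tian, *Existence of Einstein metrics on Fano manifolds*, Progr. Math. 297 (2012), 119–159.
- [Xu] C. Xu, *A minimizing valuation is quasi-monomial*, Ann. of Math. 191 (2020); numbering as in arXiv:1907.01114.
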